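\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\z}{{\bf z}}
\newcommand{\kb}{\overline{k}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\begin{document}
\title{Zeros and cycles on $p$-adic varieties of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be a $p$-adic field, that is, a finite extension of $\Q_p$.
Let $F_1,\ldots,F_r$ be forms over $K$ in $n$ variables, of positive
degrees $d_1,\ldots,d_r$, and let $X\subseteq\PP^{n-1}$ be the scheme
which they define. Our subject is the extent to which the arithmetic of
$X$ resembles that of projective space when $n$ is polynomially large in
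the degrees.

Artin's conjecture predicts that $X(K)\not=\emptyset$ whenever
$n>\sum d_i^2$. Ax and Kochen \cite{AK} proved this for all $p$ which
are large in terms of the degrees, but Terjanian \cite{Ter} found a
quartic counterexample over $\Q_2$. Worse, the examples of Arkhipov and
Karatsuba \cite{AKa}, Lewis and Montgomery \cite{LM} and Alemu \cite{Al}
show that, for any fixed $K$, no polynomial in the degree is a
sufficient number of variables. The unconditional bounds in Heath-Brown's
paper \cite{HB1}, which was our starting point, and in the recent work of
Dietmann and Wooley \cite{DW}, are for particular small degrees.

Kato and Kuzumaki \cite{KK} conjectured that Artin's bound becomes correct
if one asks for a zero-cycle of degree one instead of a point, and proved
this for a single form of prime degree. For systems of quadratic forms
it follows from a theorem of Heath-Brown \cite{HB2}, which Leep
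\cite{Leep} used to determine the $u$-invariants of $p$-adic function
fields. Further work on these conjectures is described by Wittenberg
\cite{Wi} and by Gambardella and Kartas \cite{GK}.

To have a zero-cycle of degree one is to say that the degree map
$\CH_0(X)\to\Z$ is onto, where $\CH_j(X)$ is the group of
$j$-dimensional cycles modulo rational equivalence. For projective space
the degree map is bijective, in every dimension. We shall show that the
same is true for $X$, with a polynomial bound on $n$ and with no
exceptional primes.

\begin{theorem}\label{chow}
Let $L$ be a finitely generated extension of a $p$-adic field, of
transcendence degree $\kappa\ge 0$. Let $X\subseteq\PP^{n-1}_L$ be
defined by forms of degrees $d_1,\ldots,d_r$, and let $j\ge 0$. If
\[n>\sum_{i=1}^r d_i^{\,j+\kappa+3}+3j+2\]
then the degree map $\CH_j(X)\to\Z$ is an isomorphism.
\end{theorem}

The scheme $X$ may be singular, and nothing is assumed about its
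reduction. The coefficients are integral, so that $p$-primary torsion is
excluded along with everything else.

Over algebraically closed fields, and with rational coefficients, results
of this type are due to Paranjape \cite{Pa} and to Esnault, Levine and
Viehweg \cite{ELV}. Over $p$-adic fields the case $j=0$ is among the
problems discussed by Colliot-Th\'el\`ene \cite{CT}. Koll\'ar and Szab\'o
\cite{KS} settled it for varieties with good, separably rationally
connected, reduction, and Madore \cite{Ma} for smooth cubic hypersurfaces
in at least 12 variables.

When the residue field is large we can join points by rational curves
defined over $K$ itself.

\begin{theorem}\label{req}
Suppose that $n+4>\sum_i(2d_i^3+d_i)/3$. For each $e\ge 1$ there is a
number $q_0=q_0(n,d_1,\ldots,d_r,e)$ with the following property. If the
$p$-adic field $K$ has ramification index $e$ over $\Q_p$, and its residue
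field has more than $q_0$ elements, then any two points of $X(K)$ are
joined by a chain of at most two $K$-morphisms $\PP^1\to X$. In
particular $R$-equivalence on $X(K)$ is trivial.
\end{theorem}

Both theorems require us to solve auxiliary systems of equations of
mixed degrees. We shall allow the variables $x_1,\ldots,x_n$ to carry
positive integer weights $w_1,\ldots,w_n$. A \emph{weighted form} of
degree $d\ge 1$ is a polynomial satisfying
$F(\lambda^{w_1}x_1,\ldots,\lambda^{w_n}x_n)=\lambda^dF(\x)$ identically.
The relevant hypothesis on a system of weighted forms is
\begin{equation}\label{hyp}
w_1^2+\ldots+w_n^2>d_1^2+\ldots+d_r^2.
\end{equation}

\begin{theorem}\label{large}
Fix weights and degrees satisfying (\ref{hyp}), and an integer $e\ge 1$.
Then weighted forms of these degrees have a non-trivial common zero over
every $p$-adic field of ramification index $e$ whose residue field is
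sufficiently large.
\end{theorem}

What matters for Theorem \ref{chow} is that $p$ may stay fixed here, so
that we can pass to unramified extensions of a given field. The
Ax--Kochen theorem says nothing in this situation. The method of minimal
models does apply to it, but has succeeded only for special degrees, such
as systems of quadratic forms \cite{HB2} and single forms of degree 5, 7
or 11 (see Beneish and Keyes \cite{BK}). As is explained in
\cite[\S 1]{HB1}, the difficulty is that the reduction of a form may be a
product of conjugate factors, and then it has no non-singular zero.

We shall not look for non-singular zeros at all. The solutions to a
given $p$-adic accuracy form an algebraic set over the residue field. We
single out one irreducible subset of it, by a rule which the Galois group
must respect. The rule refers to families of jets whose dimension is
nearly as large as possible.

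Several ideas from elsewhere lie behind this. Counting dimensions in Witt
coordinates goes back to Lang \cite{Lang}. Our distinguished subset is
modelled on the minimal log canonical centre, of the kind used in
characteristic zero in Koll\'ar's work \cite{Ko} on a conjecture of Ax.
Its definition is suggested by Musta\c{t}\u{a}'s description \cite{Mu} of
log canonical thresholds through jet schemes. In place of vanishing
theorems we let two points of a line collide, as in the fusion
construction of Beilinson and Drinfeld. The induction in
\S\ref{cycles}, on cycles swept out by linear spaces, is adapted from
\cite{ELV}.

The results have definite limitations. They give no new bound for the
number of variables needed to ensure a zero over $\Q_p$ itself when $p$ is
small. The proof yields no explicit value for $q_0$. Nor do we know
that the exponent in Theorem \ref{chow} is best possible.

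\begin{question}
Is $\CH_0(X)\cong\Z$ for every hypersurface of degree $d$ in more than
$d^2$ variables over a $p$-adic field?
\end{question}

We recall that a field $k$ is \emph{pseudo-algebraically closed}, or PAC,
if every non-empty geometrically integral $k$-variety has a $k$-point.
Algebraic sets over $k$ will be identified with their sets of points over
an algebraic closure $\kb$.

\section{Theorem \ref{large} --- Preliminaries}\label{prelim}

This section and the next two will establish the following result.

\begin{lemma}\label{pac}
Let $K$ be a complete discretely valued field of characteristic zero,
whose residue field $k$ is perfect and PAC. Then any system of weighted
forms $F_1,\ldots,F_r$ over $K$ satisfying (\ref{hyp}) has a non-trivial
common zero over $K$.
\end{lemma}

Let $O$ be the valuation ring and $\pi$ a uniformizer. We may assume that
the $F_i$ have coefficients in $O$. Fix a positive integer $\mu$. By
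(\ref{hyp}) we can choose a positive integer $u$ so large that
\begin{equation}\label{eta}
\eta:=u\sum_{l=1}^n w_l^2-(u+\mu)\sum_{i=1}^r d_i^2>0.
\end{equation}
Put $m_i=d_i(u+\mu)$, and let $m$ be an integer exceeding all the $m_i$
and all the $w_lu$.

Let $\widetilde{O}$ be the valuation ring of the maximal unramified
extension of $K$, and put $A=\widetilde{O}/\pi^m\widetilde{O}$.
Greenberg's construction \cite{G1} identifies $A$ with the affine space
$\kb^{\,m}$, with the following properties. (In residue characteristic
zero one simply uses the coefficients of a power series.)
\begin{enumerate}
\item[(i)] The zero of $A$ is the origin, and the ring operations are given
by polynomials over $k$.
\item[(ii)] The identification commutes with ${\rm Gal}(\kb/k)$, and takes
$O/\pi^mO$ onto $k^m$.
\item[(iii)] The reduction map $A\to\kb$ is a morphism over $k$, and it has
a multiplicative section $\tau\mapsto[\tau]$ which is also a morphism over
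$k$.
\item[(iv)] For $0\le h\le m$ the ideal $\pi^hA$ is a closed subset, of
dimension $m-h$.
\end{enumerate}
We regard $A^n$ as an affine space of dimension $nm$. A \emph{function}
on $A^n$ will mean a polynomial over $\kb$ in these $nm$ coordinates. For
a closed set $Z$ we write $I(Z)$ for the ideal of functions vanishing on
$Z$.

Put $G_i=\pi^{m-m_i}F_i$, and define the closed sets
\[Y=\{\x\in A^n:G_1(\x)=\ldots=G_r(\x)=0\}\]
and
\[N=\{\x\in A^n:x_l\in\pi^{w_lu}A\mbox{ for }1\le l\le n\}.\]
The points of $N$ are those too highly divisible by $\pi$ to be of use.
Our aim is the following statement.

\begin{lemma}\label{key}
There is an irreducible closed set $Z\subseteq Y$, stable under
${\rm Gal}(\kb/k)$, which is not contained in $N$.
\end{lemma}

Let us see why this implies Lemma \ref{pac}. Since $k$ is perfect, $Z-N$
is a geometrically integral $k$-variety, and hence has a $k$-point. Lift
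this to $\x\in O^n$, and let $v$ be the largest integer such that
$\pi^{w_lv}\mid x_l$ for every $l$. Then $v<u$. The vector $\x'$ with
entries $\pi^{-w_lv}x_l$ therefore satisfies
\[F_i(\x')\equiv 0\pmod{\pi^{\mu}}\quad(1\le i\le r),\qquad
\x'\not\equiv{\bf 0}\pmod{\pi^w},\]
where $w=\max w_l$. By Greenberg's approximation theorem \cite{G2}, if
$\mu$ is large enough in terms of the $F_i$ and $w$, then every solution
modulo $\pi^\mu$ is congruent modulo $\pi^w$ to a solution in $O^n$. This
gives the non-trivial zero required.

For the proof of Lemma \ref{key} we need some facts about orders of
vanishing. Let $\phi(\tau)$ be a morphism from the affine line to $A^n$,
or to $A$. We say that $\phi$ has \emph{contact at least $b$} with a
closed set $Z$ if $g(\phi(\tau))$ vanishes to order at least $b$ at
$\tau=1$, for every $g\in I(Z)$.

Suppose that the functions $g_1,\ldots,g_s$ have $Z$ as their set of common
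zeros. By the Nullstellensatz there is an integer $W\ge 1$ with
$I(Z)^W\subseteq(g_1,\ldots,g_s)$. This gives us the following principle.
\begin{enumerate}
\item[($*$)] If each $g_i(\phi(\tau))$ vanishes to order at least $b$ at
$\tau=1$, then $\phi$ has contact at least $b/W$ with $Z$. The number $W$
is independent of $\phi$ and $b$.
\end{enumerate}

The morphisms which concern us have the shape $\tau\mapsto\x([\tau])$,
where $\x(t)\in A[t]^n$. From now on we write $T=t-1$.

\begin{lemma}\label{cong}
If $\x,\y\in A[t]^n$ are congruent modulo $T^a$, then
\[g(\x([\tau]))\equiv g(\y([\tau]))\pmod{(\tau-1)^a}\]
in $\kb[\tau]$, for every function $g$.
\end{lemma}

A product in $A$ vanishes when either factor does. Hence every monomial in
the polynomials defining multiplication involves coordinates from both
factors. The coordinates of $[\tau]-1$ are divisible by $\tau-1$, and it
follows that those of $([\tau]-1)^az([\tau])$ are divisible by
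$(\tau-1)^a$, for any $z\in A[t]$. Since addition is given by polynomials,
and adding zero changes nothing, the coordinates of $\x([\tau])$ and
$\y([\tau])$ agree modulo $(\tau-1)^a$. This proves the lemma.

There is a partial converse.

\begin{lemma}\label{conv}
There is an integer $W_0\ge 1$, depending only on $A$, with the following
property. Let $y\in A[t]$, let $b\ge 0$ be an integer, and let
$1\le f\le m$. If $y([\tau])$ has contact at least $b$ with $\pi^fA$,
then $y$ lies in the ideal $(\pi^f,T^{\lceil b/W_0\rceil})$ of $A[t]$.
\end{lemma}

Suppose that $y=T^hy_1+\pi^iz$, with $y_1,z\in A[t]$, $i<f$ and $h\le b$.
Initially this holds with $i=0$, $h=b$, $y_1=0$ and $z=y$. By Lemma
\ref{cong} the morphism $\pi^iz([\tau])$ has contact at least $h$ with
$\pi^fA$, and hence with the larger set $\pi^{i+1}A$. The inverse image of
$\pi^{i+1}A$ under multiplication by $\pi^i$ is $\pi A$. Thus ($*$) shows
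that $z([\tau])$ has contact at least $h'=\lceil h/W_1\rceil$ with $\pi A$,
for an integer $W_1\ge 1$ depending only on $A$.

The reduction map $A\to\kb$ is a function vanishing on $\pi A$. It takes
$z([\tau])$ to $\overline{z}(\tau)$, where $\overline{z}$ is the reduction
of the polynomial $z$. Hence $T^{h'}$ divides $\overline{z}$, and so
$y\in(T^{h'},\pi^{i+1})$. After $f$ such steps we obtain the lemma, with
$W_0=W_1^m$.

\section{Families of Jets}\label{jets}

For $a\ge 1$ let $P_a$ be the set of $\x\in A[t]^n$ whose entries have
degree less than $a$. This is an affine space of dimension $nma$. By a
\emph{family of level $a$} we shall mean an irreducible closed set
$C\subseteq P_a$ such that
\begin{enumerate}
\item[(i)] ${\bf 0}\in C$; and
\item[(ii)] $T^a$ divides $G_i(\x(t))$ for every $\x\in C$ and every $i$.
\end{enumerate}
For example $\{{\bf 0}\}$ is a family. We write $c(C)$ for the codimension
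of $C$ in $P_a$. If $Z\subseteq A^n$ is closed, we write $o(C,Z)$ for the
largest integer $b\le a$ such that $\x([\tau])$ has contact at least $b$
with $Z$ for all $\x\in C$.

The next lemma allows us to add families together.

\begin{lemma}\label{fuse}
Let $C$ and $C'$ be families of levels $a$ and $a'$. Then there is a
family $C''$ of level $a+a'$ such that $c(C'')=c(C)+c(C')$, and such that
\[o(C'',Z)\ge o(C,Z)+o(C',Z)\]
for every closed set $Z\subseteq A^n$.
\end{lemma}

We shall impose the conditions defining $C$ at $t=1$ and those defining
$C'$ at $t=[\sigma]$, and then let $\sigma$ tend to 1. For
$\x\in P_{a+a'}$ and $\sigma\not=0$, let $\rho(\x)\in P_a$ be the remainder
of $\x(t)$ modulo $T^a$, and let $\rho_\sigma(\x)\in P_{a'}$ be the
remainder of $\x([\sigma]t)$ modulo $T^{a'}$.

Put $S=\kb-\{0,1\}$. For $\sigma\in S$ the element $1-[\sigma]$ is a unit
of $A$, and its inverse is given by a morphism $S\to A$. Indeed if
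$\beta=[(1-\sigma)^{-1}]$ then $\xi=1-\beta(1-[\sigma])$ lies in $\pi A$,
and the inverse is $\beta(1+\xi+\ldots+\xi^{m-1})$. The Chinese Remainder
Theorem for the moduli $(t-1)^a$ and $(t-[\sigma])^{a'}$ therefore shows
that
\[(\sigma,\x)\mapsto(\sigma,\rho(\x),\rho_\sigma(\x))\]
is an isomorphism from $S\times P_{a+a'}$ to $S\times P_a\times P_{a'}$.
Let $V$ be the inverse image of $S\times C\times C'$, and let
$\overline{V}$ be its closure in $(\kb-\{0\})\times P_{a+a'}$. Then
$\overline{V}$ is irreducible, of dimension $\dim C+\dim C'+1$.

Since $V$ contains $S\times\{{\bf 0}\}$, the point $(1,{\bf 0})$ lies on
$\overline{V}$. We take $C''$ to be an irreducible component, passing
through this point, of the section of $\overline{V}$ by $\sigma=1$. By the
principal ideal theorem we have $\dim C''=\dim C+\dim C'$, so that the
codimension is as claimed.

Now let $Z$ be closed, let $g\in I(Z)$, and put $b=o(C,Z)$ and
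$b'=o(C',Z)$. Suppose that $(\sigma,\x)\in V$. Then
\begin{equation}\label{d1}
(t-1)^a(t-[\sigma])^{a'}\mid G_i(\x(t))\qquad(1\le i\le r).
\end{equation}
Moreover $b\le a$ and $b'\le a'$, so Lemma \ref{cong} shows that
$(\tau-1)^b$ divides $g(\x([\tau]))$, and that $(\tau-1)^{b'}$ divides
$g(\x([\sigma][\tau]))=g(\x([\sigma\tau]))$. Hence
\begin{equation}\label{d2}
(\tau-1)^b(\tau-\sigma)^{b'}\mid g(\x([\tau])).
\end{equation}
The divisors in (\ref{d1}) and (\ref{d2}) are monic, so that the
coefficients of the remainders depend polynomially on $(\sigma,\x)$. Both
conditions therefore hold throughout $\overline{V}$. On setting $\sigma=1$
we see from (\ref{d1}) that $C''$ is a family, and from (\ref{d2}) that
$o(C'',Z)\ge b+b'$. This completes the proof.

We now define
\[\gamma=\inf\frac{c(C)}{a},\]
the infimum being over all $a\ge 1$ and all families $C$ of level $a$. We
do not need to know whether it is attained. A closed set $Z\subseteq A^n$
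will be called \emph{essential} if there is a $\delta>0$ such that, for
every $\ep>0$, one can find a family $C$, of some level $a$, with
\begin{equation}\label{ess}
c(C)\le(\gamma+\ep)a\qquad\mbox{and}\qquad o(C,Z)\ge\delta a.
\end{equation}
By applying Lemma \ref{fuse} to several copies of $C$ we can then make $a$
as large as we please. A closed set which contains an essential set is
itself essential.

\begin{lemma}\label{min}
There is a unique minimal essential set. It is irreducible, is stable
under ${\rm Gal}(\kb/k)$, and is contained in $Y$.
\end{lemma}

The empty set is not essential, since $o(C,\emptyset)=0$. On the other
hand, if $\x$ belongs to a family of level $a$, then the coordinates of
$G_i(\x([\tau]))$ are divisible by $(\tau-1)^a$, by Lemma \ref{cong}. Thus
($*$) shows that $Y$ is essential.

Suppose next that $Z$ and $Z'$ are both essential, with a common value of
$\delta$. Given $\ep$, take corresponding families $C$ and $C'$, of levels
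$a$ and $a'$. We use Lemma \ref{fuse} to combine $a'$ copies of $C$ with
$a$ copies of $C'$. The resulting family $C''$ has level $a''=2aa'$, and
satisfies
\[c(C'')\le(\gamma+\ep)a'',\qquad o(C'',Z)\ge\delta a''/2,\qquad
o(C'',Z')\ge\delta a''/2.\]
The ideal $I(Z)+I(Z')$ has zero set $Z\cap Z'$. Hence ($*$) gives
$o(C'',Z\cap Z')\ge\delta a''/(2W)$, with $W$ depending only on $Z$ and
$Z'$. It follows that $Z\cap Z'$ is essential. Since $A^n$ is Noetherian
there is therefore a unique minimal essential set $Z_0$, and
$\emptyset\not=Z_0\subseteq Y$.

To prove irreducibility we observe that
\begin{equation}\label{un}
o(C,Z\cup Z')\le o(C,Z)+o(C,Z')
\end{equation}
for any family $C$ and any closed sets $Z$ and $Z'$. This is trivial if
either term on the right equals the level of $C$. Otherwise there is a
$g\in I(Z)$ such that $g(\x([\tau]))$ has order exactly $o(C,Z)$ at
$\tau=1$, for all $\x$ in a non-empty open subset of $C$. There is a
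similar function $g'$ for $Z'$. The two open sets meet, because $C$ is
irreducible, and (\ref{un}) follows on considering $gg'\in I(Z\cup Z')$.

Now suppose that $Z_0=Z\cup Z'$. By (\ref{un}), at least one of $Z$ and
$Z'$ satisfies (\ref{ess}) for arbitrarily small $\ep$, with $\delta/2$ in
place of $\delta$. That set is essential, and so equals $Z_0$. Thus $Z_0$
is irreducible.

Finally, the maps $G_i$ and $\tau\mapsto[\tau]$ are defined over $k$. The
Galois group therefore permutes the families of each level, preserving
codimension and contact. Hence it permutes the essential sets, and must
fix $Z_0$. This proves the lemma.

\section{Completion of the Proof of Theorem \ref{large}}

We have not yet used the inequality (\ref{eta}). It enters in the
following lemma, which together with Lemma \ref{min} proves Lemma
\ref{key}.

\begin{lemma}\label{notess}
The set $N$ is not essential.
\end{lemma}

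The idea is that a family having high contact with $N$ can be divided by a
power of $T$, and that this lowers its codimension by more than the
definition of $\gamma$ permits.

Suppose that $C$ is a family of level $a$ satisfying (\ref{ess}) with
$Z=N$. Recall that $w=\max w_l$, and put
\[b=\left\lfloor\frac{\delta a}{W_0w}\right\rfloor,\]
so that $wb\le a$. We expand all polynomials in powers of $T$. By Lemma
\ref{conv}, if $\x\in C$ then the first $w_lb$ coefficients of $x_l$ lie in
$\pi^{w_lu}A$, a set of dimension $m-w_lu$. Consider the subset of $C$ on
which all these coefficients vanish, and let $C_1$ be a component of it
containing ${\bf 0}$. The theorem on the dimension of fibres gives
\[\dim C_1\ge\dim C-\sum_{l=1}^n w_lb(m-w_lu).\]

Let $C_2$ consist of those $\y\in P_a$ for which the remainder of
\[(T^{w_1b}y_1,\ldots,T^{w_nb}y_n)\]
modulo $T^a$ belongs to $C_1$. The last $w_lb$ coefficients of $y_l$ are
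unrestricted, so that $C_2$ is the product of $C_1$ with an affine space of
dimension $\sum w_lbm$. Thus $C_2$ is irreducible, contains ${\bf 0}$, and
satisfies
\[\dim C_2\ge\dim C+ub\sum_{l=1}^n w_l^2.\]

For $\y\in C_2$ homogeneity shows that $T^a$ divides $T^{d_ib}G_i(\y)$.
Of the first $a$ coefficients of $G_i(\y)$, therefore, all but at most
$d_ib$ vanish throughout $C_2$. Each of the others takes its values in
$\pi^{m-m_i}A$, which has dimension $m_i=d_i(u+\mu)$. We set these
remaining coefficients equal to zero, and let $C_3$ be a component,
containing ${\bf 0}$, of the resulting subset of $C_2$. Then $C_3$ is a
family of level $a$, and
\[\dim C_3\ge\dim C_2-(u+\mu)b\sum_{i=1}^r d_i^2\ge\dim C+\eta b.\]
Consequently
\[\gamma a\le c(C_3)\le c(C)-\eta b\le(\gamma+\ep)a
-\eta\left(\frac{\delta a}{W_0w}-1\right).\]
This is false if $\ep<\eta\delta/(W_0w)$ and $a$ is large enough. Lemma
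\ref{notess} follows, and with it Lemmas \ref{key} and \ref{pac}.

We can now deduce Theorem \ref{large}. A $p$-adic field $K$ of
ramification index $e$ has degree $e$ over its maximal unramified subfield
$K_0$, which has the same residue field. On taking a basis for $K$ over
$K_0$, each variable becomes $e$ variables of the same weight, and each
form becomes $e$ forms of the same degree. This preserves (\ref{hyp}), so
we may assume that $e=1$.

If the theorem were false there would be a sequence of unramified fields,
with residue fields of cardinality tending to infinity, each carrying a
counterexample with the given weights and degrees. A non-principal
ultraproduct $K^*$ of these fields would also carry a counterexample. The
residue field $k$ of $K^*$ is perfect, and it is PAC by the Lang--Weil
estimate.

We appeal to the Ax--Kochen--Ershov principle in the following form
(see \cite{AK}, \cite{Er} and \cite{AJ}). Consider henselian valued fields
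of characteristic zero which either have residue characteristic zero, or
have residue characteristic $p$ with $p$ of least positive valuation. Two
such fields are elementarily equivalent if their residue fields are, and
their value groups are. Thus $K^*$ is elementarily equivalent to
$k((\pi))$ when $k$ has characteristic zero, and otherwise to the fraction
field of the ring of Witt vectors of $k$. In either case we have a
contradiction to Lemma \ref{pac}. This proves Theorem \ref{large}.

\section{The Proof of Theorem \ref{req}}

Let $\x,\y\in K^n$ represent two points of $X(K)$. We introduce a vector
$\z$ of $n$ variables of weight 1, and one further variable $\lambda$ of
weight 2. If $F$ is one of the forms defining $X$, of degree $d$ say, we
write
\[F(\x+t\z+t^2\lambda\y)=\sum_{h=1}^{2d-1}t^h\Phi_h(\z,\lambda).\]
The terms with $h=0$ and $h=2d$ are absent since $F(\x)=F(\y)=0$. Each
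$\Phi_h$ is a weighted form of degree $h$, and has ordinary degree at most
$d$ in $(\z,\lambda)$. For $h>d$ it follows that
$\Phi_h=\lambda^{h-d}\Psi_h$, where $\Psi_h$ is a weighted form of degree
$2d-h$.

For each $F$ we impose the equations
\[\Phi_1=\ldots=\Phi_d=\Psi_{d+1}=\ldots=\Psi_{2d-1}=0.\]
The squares of their degrees sum to $(2d^3+d)/3$, while the squares of the
weights sum to $n+4$. Theorem \ref{large} therefore supplies a solution
$(\z,\lambda)\not=({\bf 0},0)$ over $K$, once the residue field is large
enough.

If $\lambda\not=0$ then $t\mapsto\x+t\z+t^2\lambda\y$ defines a morphism
$\PP^1\to X$, taking $0$ and $\infty$ to the two given points. If
$\lambda=0$ then $\z\not={\bf 0}$, and we have
\[F(\x+t\z)=\sum_{h=1}^dt^h\Phi_h(\z,0)=0\]
and
\[F(\z+t\y)=\Phi_d(\z,0)+\sum_{h=d+1}^{2d-1}t^{h-d}\Psi_h(\z,0)=0.\]
Each of the given points then either equals the point represented by $\z$,
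or is joined to it by a line in $X$. This proves the theorem.

\section{Theorem \ref{chow} --- Chains of Linear Spaces}

From now on all weights are equal to 1. We say that a field has
\emph{property $C(\nu)$} if forms of arbitrary positive degrees
$d_1,\ldots,d_r$ in more than $\sum d_i^\nu$ variables always have a
non-trivial common zero over it.

Let $\ell$ be a prime, possibly equal to $p$. For a field $E$ of
characteristic zero we write $E_\ell$ for the fixed field of a Sylow
pro-$\ell$ subgroup of its absolute Galois group. Thus every finite
extension of $E$ inside $E_\ell$ has degree prime to $\ell$, while the
degree of every finite extension of $E_\ell$ is a power of $\ell$.

\begin{lemma}\label{syl}
If $E$ has finite transcendence degree $\kappa$ over a $p$-adic field $K$,
then $E_\ell$ has property $C(\kappa+2)$.
\end{lemma}

Let $K_1$ be the algebraic closure of $K$ in $E_\ell$. A system of forms
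over $K_1$ is defined over some $p$-adic field $K'\subseteq K_1$. For each
prime $f\not=\ell$ the unramified extension of $K'$ of degree $f$ is Galois,
and so must lie in $E_\ell$, and hence in $K_1$. These extensions all have
the same ramification index. On taking $f$ large we see from Theorem
\ref{large} that $K_1$ has property $C(2)$.

The rest is the argument of Tsen and Lang \cite{Lang}. Property $C(\nu)$
passes to algebraic extensions, as one sees by taking a basis. It also
implies property $C(\nu+1)$ for the field of rational functions in one
variable. For if we look for a zero in polynomials of degree less than $D$,
we have $nD$ unknown coefficients, and each form of degree $d_i$ gives
$d_iD+O(1)$ equations of degree $d_i$. It then suffices to take $D$ large.
Since $E_\ell$ has transcendence degree $\kappa$ over $K_1$, the lemma
follows.

Now let $F_1,\ldots,F_r$ be forms in $n$ variables over a field $E$. We
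call a subspace of $E^n$ \emph{null} if each $F_i$ restricts to the zero
polynomial on it. Two null subspaces of dimension $s+1$ are
\emph{adjacent} if they lie in a common null subspace of dimension $s+2$.

\begin{lemma}\label{chain}
Suppose that $E$ has property $C(\nu)$ with $\nu\ge 1$, that $s\ge 0$, and
that
\[n>\sum_{i=1}^r d_i^{\,\nu+s+1}+3s+2.\]
Then there are null subspaces of dimension $s+1$, and any two of them are
connected by a finite chain in which consecutive members are adjacent.
\end{lemma}

We begin with the second assertion. Let $\x_0,\ldots,\x_s$ and
$\z_0,\ldots,\z_s$ be bases for the two subspaces. We shall choose vectors
$\y_0,\ldots,\y_s$ in turn, in such a way that each block of $s+2$
consecutive terms of the sequence
\[\x_0,\ldots,\x_s,\;\y_0,\ldots,\y_s,\;\z_0,\ldots,\z_s\]
is a basis for a null subspace. The runs of $s+1$ consecutive terms will
then span the members of the required chain.

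Throughout the construction we ensure that, in each block, the vectors
chosen so far are independent and span a null subspace. This is true at
the outset, since no block contains both an $\x_i$ and a $\z_h$. Let $\y$
be the next vector to be chosen. We require it to be a non-zero element of
a fixed complement to the span of all the vectors already present. This
imposes at most $3s+2$ linear conditions, and takes care of independence.

The vector $\y$ belongs to $s+2$ blocks. Let $V$ be the span of the vectors
already chosen in one of them, so that $\dim V\le s+1$. If $F$ is one of our
forms, of degree $d$, we need $F({\bf v}+\y)$ to vanish identically for
${\bf v}\in V$. This requires the equation $F(\y)=0$, which is common to all
the blocks, and at most $\binom{d-h+s}{s}$ equations of degree $h$ in $\y$,
for each $h$ with $1\le h<d$. The sum of the $\nu$-th powers of the degrees
of all the equations arising from $F$ is therefore at most
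\begin{eqnarray*}
d^\nu+(s+2)d^{\nu-1}\sum_{h=1}^{d-1}h\binom{d-h+s}{s}
&=&d^\nu+(s+2)d^{\nu-1}\left\{\binom{d+s+1}{s+2}-d\right\}\\
&=&d^\nu\left\{\binom{d+s+1}{s+1}-(s+1)\right\}.
\end{eqnarray*}

We claim that $\binom{d+g}{g}-g\le d^g$ for every $g\ge 0$. There is
equality for $g=0$. When $g$ is increased by 1 the left-hand side increases
by $\binom{d+g}{g+1}-1$. This is the number of non-decreasing sequences of
length $g+1$ from $\{1,\ldots,d\}$ whose last term is not 1, and so is at
most $d^{g+1}-d^g$. The claim follows.

Thus $F$ contributes at most $d^{\nu+s+1}$, and property $C(\nu)$ provides a
suitable $\y$. This proves the second assertion. The first is proved by
choosing $s+1$ vectors successively in the same way, with only one block to
consider.

\section{The Proof of Theorem \ref{chow}}\label{cycles}

It suffices to show that, for each prime $\ell$, the degree map from
\[H=\CH_j(X)\otimes\Z_{(\ell)}\]
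to $\Z_{(\ell)}$ is an isomorphism. We use the basic properties of proper
push-forward, as given by Fulton \cite[\S 1.4]{Fu}.

Let $0\le s\le j$. By an \emph{$s$-pair} $(E,V)$ we mean a finitely
generated extension $E$ of $L$, of transcendence degree $j-s$, together with
a null subspace $V\subseteq E^n$ of dimension $s+1$. There is a normal
projective $L$-variety $B$, with function field $E$, on which $V$ extends to
a subbundle ${\cal V}$ of the trivial bundle of rank $n$. To find one, start
with any projective model and normalize the closure of the graph of its
rational map to the Grassmannian. Finitely many subspaces can be handled
simultaneously in this way.

The projective bundle $\PP({\cal V})$ of lines in ${\cal V}$ has dimension
$j$, and maps to $X$. We write $[E,V]\in H$ for the push-forward of its
fundamental class. This depends only on the map at the generic point, and
hence not on $B$. We record three immediate properties.
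\begin{enumerate}
\item[(a)] If $E'$ is a finite extension of $E$ then
$[E',V\otimes E']=[E':E]\,[E,V]$.
\item[(b)] If $s<j$ and $V$ is defined over a finite extension of $L$, then
$[E,V]=0$, since the image of $\PP({\cal V})$ has dimension $s$.
\item[(c)] If $s=j$ then $[E,V]$ has degree $[E:L]$.
\end{enumerate}
Let $H_s$ be the $\Z_{(\ell)}$-submodule of $H$ generated by the classes of
the $s$-pairs, and put $H_{j+1}=0$. The generic point of a
$j$-dimensional subvariety of $X$ gives a $0$-pair whose class is that of
the subvariety. Thus $H_0=H$.

\begin{lemma}\label{adj}
If $(E,V)$ and $(E,V')$ are $s$-pairs, with $V$ and $V'$ adjacent, then
$[E,V]-[E,V']\in H_{s+1}$.
\end{lemma}

Let $U$ be a null subspace of dimension $s+2$ containing $V$ and $V'$.
Choose $B$ so that all three extend to subbundles ${\cal U}$, ${\cal V}$ and
${\cal V}'$. The quotient of linear forms on $U$ with kernels $V$ and $V'$
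is a rational function on $\PP({\cal U})$. Its divisor has the shape
\[\PP({\cal V})-\PP({\cal V}')+\sum_Dn_D\,\PP({\cal U}|_D),\]
where $D$ runs over the prime divisors of $B$. If $s=j$ there are no such
divisors. If $s<j$ then the function field of $D$, together with the generic
fibre of ${\cal U}|_D$, is an $(s+1)$-pair. The lemma follows on pushing
forward to $X$.

By Lemmas \ref{syl} and \ref{chain} there is a null subspace of dimension
$j+1$ over $L_\ell$. It is defined over a finite extension $L_0$ of $L$, of
degree prime to $\ell$. We can therefore fix a null subspace
$V_s\subseteq L_0^n$ of dimension $s+1$, for each $s\le j$.

Let $(E,V)$ be any $s$-pair. The absolute Galois group of $E_\ell$ is a
pro-$\ell$ group, and it permutes the $L$-embeddings of $L_0$ into
$\overline{E}$. The number of these is prime to $\ell$, so that one of them
is fixed. We may therefore regard $L_0$ as a subfield of $E_\ell$.

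According to Lemma \ref{syl} the field $E_\ell$ has property $C(\nu)$ with
$\nu=\kappa+j-s+2$. Since $\nu+s+1=j+\kappa+3$, the hypothesis of Theorem
\ref{chow} allows us to apply Lemma \ref{chain}. We obtain a chain of
adjacent null subspaces over $E_\ell$, leading from $V$ to $V_s$. This chain,
and the subspaces which exhibit the adjacencies, are defined over a finite
extension $E'$ of $E$ which contains $L_0$ and has degree prime to $\ell$.
Property (a) and Lemma \ref{adj} now give
\begin{equation}\label{fin}
[E':E]\,[E,V]\equiv[E',V_s\otimes E']\pmod{H_{s+1}}.
\end{equation}

When $s<j$ the right-hand side of (\ref{fin}) vanishes, by (b). Since
$[E':E]$ is a unit in $\Z_{(\ell)}$ we deduce that $H_s\subseteq H_{s+1}$,
and hence that $H=H_j$. When $s=j$ the right-hand side is a multiple of
$[L_0,V_j]$, by (a). Thus $H$ is generated by this single class. By (c) its
degree is $[L_0:L]$, which is a unit in $\Z_{(\ell)}$. The degree map
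$H\to\Z_{(\ell)}$ is therefore an isomorphism, and Theorem \ref{chow} is
proved.

\begin{thebibliography}{99}

\bibitem{Al} Y. Alemu, On zeros of forms over local fields,
{\em Acta Arith.}, 45 (1985).

\bibitem{AJ} S. Anscombe and F. Jahnke, The model theory of Cohen rings,
{\em Confluentes Math.}, 14 (2022).

\bibitem{AKa} G.I. Arkhipov and A.A. Karatsuba, Local representation of zero
by a form, {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 45 (1981).

\bibitem{AK} J. Ax and S. Kochen, Diophantine problems over local fields, I
and II, {\em Amer. J. Math.}, 87 (1965).

\bibitem{BK} L. Beneish and C. Keyes, Effective Bertini theorems and zeros of
$p$-adic forms of degrees 7 and 11, arXiv:2508.20192.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, Vari\'et\'es presque rationnelles,
leurs points rationnels et leurs d\'eg\'en\'erescences, in {\em Arithmetic
geometry}, Lecture Notes in Math. 2009, Springer, 2011.

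\bibitem{DW} R. Dietmann and T.D. Wooley, Systems of cubic forms:
semistability, minimal models and local solubility, arXiv:2612.43720.

\bibitem{Er} Yu.L. Ershov, On the elementary theory of maximal normed fields,
{\em Dokl. Akad. Nauk SSSR}, 165 (1965).

\bibitem{ELV} H. Esnault, M. Levine and E. Viehweg, Chow groups of projective
varieties of very small degree, {\em Duke Math. J.}, 87 (1997).

\bibitem{Fu} W. Fulton, {\em Intersection theory}, second edition, Springer,
1998.

\bibitem{GK} F. Gambardella and K. Kartas, Transfer principles and the
Kato--Kuzumaki conjecture, arXiv:2603.01815.

\bibitem{G1} M.J. Greenberg, Schemata over local rings,
{\em Ann. of Math. (2)}, 73 (1961).

\bibitem{G2} M.J. Greenberg, Rational points in Henselian discrete valuation
rings, {\em Publ. Math. IH\'ES}, 31 (1966).

\bibitem{HB1} D.R. Heath-Brown, Zeros of $p$-adic forms,
{\em Proc. London Math. Soc. (3)}, 100 (2010).

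\bibitem{HB2} D.R. Heath-Brown, Zeros of systems of ${\mathfrak p}$-adic
quadratic forms, {\em Compos. Math.}, 146 (2010).

\bibitem{KK} K. Kato and T. Kuzumaki, The dimension of fields and algebraic
$K$-theory, {\em J. Number Theory}, 24 (1986).

\bibitem{Ko} J. Koll\'ar, A conjecture of Ax and degenerations of Fano
varieties, {\em Israel J. Math.}, 162 (2007).

\bibitem{KS} J. Koll\'ar and E. Szab\'o, Rationally connected varieties over
finite fields, {\em Duke Math. J.}, 120 (2003).

\bibitem{Lang} S. Lang, On quasi algebraic closure,
{\em Ann. of Math. (2)}, 55 (1952).

\bibitem{Leep} D.B. Leep, The $u$-invariant of $p$-adic function fields,
{\em J. Reine Angew. Math.}, 679 (2013).

\bibitem{LM} D.J. Lewis and H.L. Montgomery, On zeros of $p$-adic forms,
{\em Michigan Math. J.}, 30 (1983).

\bibitem{Ma} D.A. Madore, \'Equivalence rationnelle sur les hypersurfaces
cubiques de mauvaise r\'eduction, {\em J. Number Theory}, 128 (2008).

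\bibitem{Mu} M. Musta\c{t}\u{a}, Singularities of pairs via jet schemes,
{\em J. Amer. Math. Soc.}, 15 (2002).

\bibitem{Pa} K.H. Paranjape, Cohomological and cycle-theoretic connectivity,
{\em Ann. of Math. (2)}, 139 (1994).

\bibitem{Ter} G. Terjanian, Un contre-exemple \`a une conjecture d'Artin,
{\em C. R. Acad. Sci. Paris}, 262 (1966).

\bibitem{Wi} O. Wittenberg, Sur une conjecture de Kato et Kuzumaki concernant
les hypersurfaces de Fano, {\em Duke Math. J.}, 164 (2015).

\end{thebibliography}
\end{document}
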